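\documentclass{amsart}
\usepackage{palatino}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}
\usepackage[hmargin=3cm,vmargin=2.4cm]{geometry}
\usepackage[breaklinks]{hyperref}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand*{\lr}[1]{\langle {#1}\rangle}
\newcommand\pr{\noindent\textit{Proof} : }
\newcommand\tr{\operatorname{tr}}
\newcommand\End{\operatorname{End}}
\newcommand\dist{\operatorname{dist}}
\newcommand\vol{\widehat{\operatorname{vol}}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\D{\mathscr{D}}
\newcommand\E{\mathscr{E}}
\newcommand\eps{\varepsilon}
\newcommand\SI{{\textstyle\sum\!\int}}

\begin{document}
\title[Torsion Ceresa cycles and gonality]{Curves with torsion Ceresa cycle modulo algebraic equivalence have bounded gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
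We prove that there is an absolute bound for the gonality of a complex curve whose Ceresa cycle is torsion modulo algebraic equivalence.
\end{abstract}
\maketitle

\section{Introduction}
Let $C$ be a smooth projective complex curve of genus $g\geq 2$, embedded in its Jacobian $J$, and let $C^-$ be its image under $-1$. The \emph{Ceresa class} $\mathfrak z(C)=[C]-[C^-]$ is a homologically trivial element of the group $A_1(J)$ of $1$-cycles modulo algebraic equivalence. It vanishes for hyperelliptic curves, and has infinite order for a very general curve of genus $\geq 3$ \cite{C}. This leaves open the question of which curves are the exceptions.

Beauville and Schoen \cite{BS} found the first non-hyperelliptic one. Others followed \cite{QZ,LS}, and there is now a family of quartics with generic Hodge group and torsion normal function \cite{X}. In the other direction, non-vanishing has been proved for particular curves and families, see for instance \cite{H,Bl,SS}. More is known about the weaker property of being nonzero modulo \emph{rational} equivalence. It holds for many modular curves \cite{KLQY}, and off a countable subset of a dense open subset of $\mathcal M_g$ \cite{GZ,Ha,KT}.

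In this paper we show that every exception is close to being hyperelliptic: \emph{if $\mathfrak z(C)$ is torsion, then $C$ is a cover of $\mathbb P^1$ of degree bounded by an absolute constant}. Nothing is assumed on the genus, the field of definition, the reduction or the endomorphisms of $J$.

The proof starts from Zhang's formula \cite{Z3} for the height $h$ of the modified diagonal cycle. As in the work of Wilms \cite{W}, we apply arithmetic positivity theorems on $C\times C$. If $\mathfrak z(C)$ is torsion, a Casimir element of the motivic Galois group expresses $h$ through local integrals, and when the gonality is large this makes $h$ small. We show that $h$ can be small only if $C$ is a double cover of a curve of much smaller genus; the Casimir element then gives a contradiction. At one point we use the Hodge standard conjecture for abelian varieties over finite fields. By \cite{Mi} it follows from the Hodge conjecture for CM abelian varieties, proved in the recent preprint \cite{O}.

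\medskip
\section{Main result}
\begin{thm}
There is an integer $\gamma_0$ such that $\mathfrak z(C)\neq 0$ in $A_1(J)\otimes\Q$ for every complex curve $C$ of gonality $>\gamma_0$.
\end{thm}

Suppose not. Then there is a sequence of curves with torsion Ceresa class and gonality tending to infinity. Spreading out each curve and each algebraic equivalence, and specializing to a general closed point, we may assume that the curves are defined over $\bar\Q$. We omit the index of the sequence, and take limits along a fixed nonprincipal ultrafilter. The constants implied by $\ll$ and $O(\ )$ depend neither on the index nor on the place.

\subsection{A variant of the gonality}
For a divisor $Z$ on $C\times C$, let $d_1,d_2$ be its degrees over the two factors and $z$ the endomorphism of $J$ which it induces. We have $Z\cdot Z'=d_1d'_2+d_2d'_1-\tr(z^\dagger z')$, where $\dagger$ is the Rosati involution and the trace is taken on $H^1$. If $Z$ is irreducible and not a fibre, then $\|z\|^2\leq d_1d_2$, and the adjunction and Hurwitz formulas give
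\begin{equation}\label{adj}
-Z^2\leq (2g-2)\min(d_1,d_2)\,.
\end{equation}
A \emph{bounded curve} is a sequence of such curves with $d_1,d_2$ bounded, taken modulo the ultrafilter. The form $(Z,Z'):=\lim\tr(z^\dagger z')/2g$ is positive semi-definite. It satisfies $(Z,Z)\leq\min(d_1,d_2)$, and $(Z,Z')\leq0$ for $Z\neq Z'$.

Let $\gamma=\gamma(C)\geq1$ be the infimum of the numbers $a$ for which there is an effective $\Q$-divisor with $d_1=d_2=a$ and $z=0$, containing the diagonal $\Delta$ with multiplicity $1$.

\begin{lem}\label{gon}
For any sequence of curves whose gonality tends to infinity, $\gamma$ tends to infinity.
\end{lem}
\pr Otherwise, choose such a sequence for which $a=\lim\gamma$ is less than twice its infimum over all such sequences, and divisors $D$ realizing this limit. For a bounded curve $Y$ let $c(Y)$ be the limit of its multiplicity in $D$, so that $\sum c(Y)d_i(Y)\leq a$. By \eqref{adj}, the part of $D$ with multiplicities $\leq\eps$ has square norm $\leq\eps a$ for $(\ ,\ )$. Hence $\sum c(Y)Y=0$ in the associated Hilbert space.

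Call \emph{null} a real function $c'$ on bounded curves with $\sum|c'|(d_1+d_2)<\infty$ and $\sum c'(Y)Y=0$. Its positive and negative parts are null too, since $(c'_+,c'_+)=(c'_+,c'_-)\leq0$. Join $Y$ to $Y'$ when $(Y,Y')<0$, and let $\mathscr C$ be the connected component of $\Delta$. A nonnegative null function which vanishes at $Y'$ vanishes at its neighbours, as one sees by pairing with $Y'$. Therefore every null function is proportional to $c$ on $\mathscr C$.

Since $c$ is null, there is a bounded curve $Z$ with $(Z,\Delta)<0$. If $Y$ is a bounded curve, every component $Y'$ of $Z\circ Y$ is equal or joined to $Y$. Indeed, $Y'$ is the image of a curve of triples $(x_1,x_2,x_3)$ with $(x_1,x_2)\in Y$ and $(x_2,x_3)\in Z$. This curve dominates $Z$, and its subscheme $x_2=x_3$ maps into $Y$; so $Y'\cdot Y\gg Z\cdot\Delta\gg g$ if $Y'\neq Y$. Thus $\mathscr C$ is stable under composition with $Z$, and likewise with its transpose ${}^tZ$.

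The function $Z\circ c$ is null, hence proportional to $c$ on $\mathscr C$; comparing degrees, the factor is $d_2(Z)$. This says that $c(Y)$ is a weighted mean of the values of $c$ on the components of ${}^tZ\circ Y$. The same holds with $Z$ and ${}^tZ$ exchanged. By the maximum principle, the summable function $c$ is equal to $1$ on the components of all composites of $Z$ and ${}^tZ$. So these components are finite in number, and form the equivalence relation of a map $\pi:C\to C'$ of degree $d$, with $2\leq d\leq a$. The gonality of $C'$ tends to infinity, and the divisor $(\pi\times\pi)_*D$ shows that $\lim\gamma(C')\leq a/d$. This contradicts the choice of $a$.\qed

\subsection{Heights}
We use adelic line bundles \cite{Z2} with real coefficients, over a large enough number field $K$. The sign $\sum$ before a local quantity denotes the sum over the places, with weights $[K_v:\Q_v]/[K:\Q]$. Under an integral sign we write $L$ for $c_1(L)$. A family of functions $u=(u_v)$ is viewed as a metric on the trivial bundle. If $\hat D$ is a divisor $D$ with Green function $G$, we have \cite{CT}
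\begin{equation}\label{ind}
\hat D\cdot L_1\cdots L_d=(L_1\cdots L_d)_{|D}+\SI G\,L_1\cdots L_d\,.
\end{equation}
On a curve we put $\D(u)=-\int u\,dd^cu$. The Hodge index theorem gives, for $L$ of degree $0$,
\begin{equation}\label{hit}
L^2\leq0\,,\qquad (\SI u\,L)^2\leq -L^2\cdot\textstyle\sum\D(u)\,.
\end{equation}

We recall some facts from \cite{Z1,Z3}. Map $C$ to $J$ by $x\mapsto x-K_C/(2g-2)$, and let $\lr{\ ,\ }$ be the N\'eron--Tate pairing. For $a\in\End(J)\otimes\R$, let $t_a$ be the pull back to $C\times C$ of the Poincar\'e bundle, with its canonical metric, whose height is $-\lr{ax,y}$. Put $\theta_a=-\frac12t_{a|\Delta}$; it is nef if $a\geq0$. We write $t,\theta$ when $a=1$. The curvature of $\theta$ is $g\mu$, where $\mu$ is the canonical probability measure. Put
\[w=\theta^2\,,\qquad \xi=\frac1g\Bigl(\theta-\frac{w}{2g}\Bigr)\,,\qquad\omega=2\theta-2\xi\,.\]
Then $\xi^2=0$, $\xi\theta=w/2g$, and $\omega$ is the admissible canonical bundle, which is nef. We denote pull backs to $C\times C$ by indices $x,y$. The bundle $\hat\Delta=t+\xi_x+\xi_y$ is the diagonal with its admissible Green function $G$, and $\hat\Delta_{|\Delta}=-\omega$. We have $dd^cG(\cdot,y)=\mu-\delta_y$ and $\int G(\cdot,y)\mu=0$; the kernel $G$ is of positive type.

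The Deligne pairing along $y$ of $t(x,y)$ and $t(x',y)$ is $t(x,x')$. That of $t$ with $L_y$ is trivial if the underlying class of $L$ is a multiple of $K_C$. Put $\nu_{a,b}=-c_1(t_a)c_1(t_b)$ and $\nu=\nu_{1,1}$. For commuting symmetric $a,b$, \eqref{ind} gives
\begin{equation}\label{zh}
t\,t_at_b=4\theta_a\theta_b+4\xi\theta_{ab}-\SI G\,\nu_{a,b}\,;\quad\text{in particular}\quad h:=t^3=4w+\frac{2w}g-\SI G\,\nu\,.
\end{equation}

We need the structure of such measures. At a finite place let $B$ be the abelian part of the reduction of $J$, $\Lambda$ the cocharacter group of its toric part, and $E$ any elliptic curve over the algebraic closure of the residue field. Put $J^\flat=B\times(E\otimes\Lambda)$, polarized by the polarization of $B$ and the monodromy pairing. Gubler's formula for canonical measures \cite{Gu,GS} can be stated as follows. A variety $S$ of dimension $d$ mapping to $J^k$ carries a measure $m_S$, supported on a skeleton, with values in the numerical classes of effective real $d$-cycles on $(J^\flat)^k$, such that
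\[c_1(L_1)\cdots c_1(L_d)=L_1^\flat\cdots L_d^\flat\cdot m_S\]
for all Poincar\'e bundles $L_i$. On a face of the skeleton of a polystable alteration, $m_S$ is a Lebesgue measure times the product of two cycles: the image of the corresponding stratum in $B^k$, and the subvariety of $(E\otimes\Lambda)^k$ given by the direction of the face. In particular $m_{S\times S'}=m_S\times m_{S'}$. At an infinite place the same holds trivially, with $J^\flat=J$ and the tangent planes of $S$ viewed as invariant currents. So we may compute as in cohomology, and we get:
\begin{itemize}
\item[(i)] A product of Poincar\'e bundles $t(x_i,y_i)$ has zero measure if three of the $x_i$ are functions on a factor which is a curve, and the other variables do not depend on that factor.
\item[(ii)] If $Z$ is a curve and $M$ a linear combination of bundles $t(f(z),y)$ on $Z\times C$, the measure $\nu_M:=-c_1(M)^2$ is nonnegative.
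\item[(iii)] The $1$-cycle $\int f\,m_C$ defines a symmetric operator $T_f$ on $H^1(J^\flat)$, with $T_1=1$, $T_f\geq0$ for $f\geq0$, and $\int f(x)f'(y)\,\nu_{a,b}=\tr(a^\dagger T_{f'}bT_f)$.
\end{itemize}
The measure $\nu$ has marginals $2\theta$. At a finite place it is $2(\partial_x\partial_yG)^2dx\,dy$ on the square of the skeleton, plus point masses on the diagonal. At an infinite place it is a constant times $|\partial_x\bar\partial_yG|^2$, the square of the Bergman kernel, and $\nu\leq2\theta_x\theta_y$.

\subsection{Algebraic triviality}
If $\iota$ is an involution of $C$, we put $e=\frac12(1+\iota)$ and $p=1-e$.

\begin{lem}\label{cas}
Assume that $\mathfrak z(C)$ is torsion. Then $h\geq0$ and $|t^2t_a|\leq\|a\|h$ for all $a$. Moreover, for $a,b\in\{1,p,e\}$ there are measures $\sigma_{a,b}$ at each place, with the following properties.

$a)$ $\sigma_{a,a}$ is nonnegative with marginals $2\theta_a$, and $\sigma_{p,p}$ is invariant under $1\times\iota$.

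$b)$ $|\int G\,\sigma_{p,e}|\leq\int G\,\nu_{p,e}$.

$c)$ $h+3\SI G\,\sigma_{1,1}=6w/g$, \ and \ $t\,t_pt_e+\SI G\,(\sigma_{p,p}+2\sigma_{p,e})=4\xi\theta_p$.
\end{lem}
\pr Let $H=H^1(C,\R)$, for some complex embedding. For $1$-cycles $Y,Y'$ on $C^3$ and a $3$-cycle $\Theta$ on $C^6$, let $[Y,Y';\Theta]$ be the height of $(Y\times Y')\times\Theta\subset C^6\times C^6$ for the six bundles $t(x_i,y_i)$. By \eqref{ind} and (i), it depends only on the rational equivalence classes of $Y$ and $Y'$. It vanishes when one factor of $Y$ is the divisor $K_C/(2g-2)$. So the small diagonal and the modified diagonal $\Gamma$ based at this divisor give the same number $\lr\Theta:=[\Gamma,\Gamma;\Theta]$. We view $\Theta$ as an endomorphism of $H^{\otimes3}$. Deligne pairings give $\lr{a\otimes b\otimes c}=t_at_bt_c$.

By the formulas of \cite[Theorem 1.5.5]{Z3}, $\Gamma$ is algebraically trivial with rational coefficients. Write $\Gamma=\Psi\alpha$, with $\alpha\in\operatorname{Pic}^0(D)\otimes\Q$ and $\Psi$ a family of $1$-cycles over a curve $D$. Let $\psi:H^1(D)\to H^{\otimes3}$ be the map induced by $\Psi$, and $\psi^*$ its adjoint for the Hodge metrics. The function $[\Psi\alpha,\Psi\alpha';\Theta]$ is bi-additive, and comes from a Weil height on $D\times D$ whose correspondence class is $\pm\psi^*\Theta\psi$. It is therefore the N\'eron--Tate pairing $\pm\lr{\psi^*\Theta\psi\,\alpha,\alpha'}$. The sign is universal. It is $+$, since $[\alpha\times\Delta,\alpha\times\Delta;1]=2g\lr{\alpha,\alpha}$ for $\alpha\in J$.

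Thus $\lr\Theta$ depends only on the endomorphism $\Theta$, is nonnegative if $\Theta\geq0$, and is zero if $\Theta$ kills $V:=\operatorname{Im}\psi$. This proves the first assertion. Note that $V$ has Hodge types $(2,1)$ and $(1,2)$.

Let $\mathbb G\subset\operatorname{Sp}(H)$ be the group fixing all algebraic classes in the tensor powers of $H$. By \cite{Li,J} it is reductive, and its invariants are algebraic. It preserves $V$ and contains the Hodge circle, so its unitary complex points form a Zariski dense compact group. Let $X$ be the operator equal to $1$ on $H^{1,0}$ and to $-1$ on $H^{0,1}$. Let $\Omega$ be the mean of $X'\otimes X'$ over the conjugates $X'$ of $X$ under this compact group. It is a real algebraic class on $C^4$. Each $X'$ is a Hermitian involution, commutes with $\End(J)$, and satisfies $X'^\dagger=-X'$. On $V$ the sum of the three copies of $X'$ has square $1$. Hence
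\begin{equation}\label{rel}
1+\Omega_{12}+\Omega_{13}+\Omega_{23}\quad\text{kills }V\,.
\end{equation}

Represent $\Omega_{a,b}=\Omega\circ(a\otimes b)$ by a $2$-cycle on $C^4$, with coordinates $(x_1,y_1,x_2,y_2)$. Since $X'a$ is skew, we can take it antisymmetric under $x_1\leftrightarrow y_1$. Then $\lr{\Omega_{a,b}\otimes1}$ is the height of $\Omega_{a,b}\times C\times C$ for
\[t(x_1,x)\,t(x_2,x)\,t(y_1,y)\,t(y_2,y)\cdot(\hat\Delta-\xi_x-\xi_y)\,.\]
Let $\sigma_{a,b}$ be the image on $C\times C$ of the measure of the first four bundles, and apply \eqref{ind}. The term $x=y$ vanishes by antisymmetry. The Deligne pairing of the four bundles along all variables but $x$ extends to $J$, and is homogeneous of degree $2$ in $x$. So it is a canonically metrized bundle, determined by its cohomology class; since $(X'a)^\dagger X'b=-ab$, it is $2\theta_{ab}$. The same holds for $y$. Therefore $\sigma_{a,b}$ has marginals $2\theta_{ab}$, and
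\[\lr{\Omega_{a,b}\otimes1}=\SI G\,\sigma_{a,b}-4\xi\theta_{ab}\,.\]
The first formula of $c)$ now follows from \eqref{rel}. For the second, compose \eqref{rel} with $p\otimes p\otimes e$. Since $\Gamma$ is invariant under $\iota$, terms with an odd number of factors $p$ vanish. So in each of the four terms we may replace by $1$ a projector on which $\Omega$ does not act, and we get $\lr{1\otimes p\otimes e}+\lr{\Omega_{p,p}\otimes1}+2\lr{\Omega_{p,e}\otimes1}=0$.

It remains to prove $a)$ and $b)$. To a cycle $S$ associate the total mass $S^\flat$ of $m_S$. A complete contraction of algebraic tensors is the degree of a product of bundles $t$ on a product of cycles. It is thus the total mass of a canonical measure, and is unchanged by $\flat$. At a finite place, the Hodge standard conjecture for the powers of $J^\flat$ \cite{O,Mi} says that the contraction of an algebraic tensor with itself is a definite form, modulo numerical equivalence. At an infinite place this is Hodge theory. It follows that $\flat$ preserves all identities between algebraic tensors, and hence positivity and operator norms.

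The tensor $\Omega$ acts on $\End(H)$ in two ways: as the mean $\Omega'$ of $u\mapsto X'uX'$, of norm $\leq1$, and as the mean $\Omega''$ of $u\mapsto X'\tr(X'u)$, which is $\geq0$. As in (iii), $\int f(x)f'(y)\,\sigma_{a,a}$ is the trace of the composite of $\Omega''^\flat$ with $u\mapsto(aT_fa)\,u\,(aT_{f'}a)$. This proves $a)$, because $T_{f\circ\iota}=\iota T_f\iota$. Similarly, with $u=pT_fe$,
\[\Bigl|\int f(x)f(y)\,\sigma_{p,e}\Bigr|=|\tr(u^\dagger\,\Omega'^\flat u)|\leq\tr(u^\dagger u)=\int f(x)f(y)\,\nu_{p,e}\,.\]
Since $G$ is of positive type, $b)$ follows.\qed

\subsection{Green functions}
In this subsection the place $v$ is fixed and $g$ is large. Put
\[U(x)=\int|G(x,z)|\,\mu(z)\,,\qquad N_v=\int U\,\theta\,,\qquad N=\sum N_v\,.\]
We have
\begin{equation}\label{U}
G(x,y)\geq-U(x)-U(y)\,,\qquad\D(U)\leq2N_v/g\,.
\end{equation}
Indeed, $u=\min(G(x,\cdot),G(y,\cdot))$ satisfies $dd^cu=\mu-m$ for a probability measure $m$. Hence $G(x,y)\geq u(x)=\int u\mu+\int G(x,\cdot)m\geq\int u(\mu+m)=2\int u\mu+\D(u)$, which gives the first inequality. The second holds because $U=2\int\max(-G(\cdot,z),0)\mu(z)$, so that $dd^cU\geq-2\mu$.

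We now define a function $\lambda\geq0$, the size of $G$ near the diagonal. If $v$ is finite, put $\lambda(x)=G(\bar x,\bar x)$, where $\bar x$ is the retraction of $x$ to the skeleton. Then $G(x,y)\leq\lambda(x)$ on the skeleton, and $\kappa:=c_1(\omega+\lambda)$ is the canonical divisor of the graph \cite{Z1}, so $\kappa\geq0$.

Let $v$ be infinite. On the collar of each short geodesic, replace the hyperbolic metric by its regularized maximum with a flat metric of fixed circumference; then rescale. We get a conformal metric, with area form $\rho$, of bounded nonpositive curvature and injectivity radius $\geq10$. Outside the flat cylinders its area is $O(g)$. By the mean value inequality, $\theta\ll\rho$. Put $\ell=\log^+(1/\dist)$. We claim that
\begin{equation}\label{grad}
|\nabla_xG(x,y)|\ll1+1/\dist(x,y)\,.
\end{equation}
The flux of $G(\cdot,y)$ through a level curve is at most $1$, so its energy on $\{r<G<r'\}$ is at most $r'-r$. On the ball of radius $\frac12\min(1,\dist(x,y))$ about $x$, it is the real part of a holomorphic function, up to a term with bounded gradient. If this function has derivative $M$ at $x$ after rescaling the ball, it covers univalently a disc of radius $\gg M$, by Bloch's theorem. So $M^2\ll M+1$, which proves \eqref{grad}.

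Let $\lambda(x)$ be $\lim_{y\to x}(G-\ell)(x,y)$ plus a large absolute constant. By \eqref{grad}, $G=\lambda(x)+\ell+O(1)$ for $\dist\leq1$; in particular $\lambda$ has bounded oscillation on unit balls. Since $G(x,\cdot)$ is subharmonic away from $x$ and has mean $0$, we get
\[G\leq\lambda(x)+\ell\quad\text{everywhere},\qquad\lambda\geq1\,.\]
The energy of $\min(G(x,\cdot),r)$ is $r+\int\max(G(x,\cdot)-r,0)\mu$, so the energy of $G(x,\cdot)$ outside the unit ball about $x$ is $O(\lambda(x))$. The form $\kappa=c_1(\omega+\lambda)$ is the Chern form of $K_C$ for our metric, so $0\leq\kappa\ll\rho$.

In both cases we put $R_v=\int\lambda\,\theta$ and $R=\sum R_v$. Note that $R\geq g$. Integration by parts gives
\begin{equation}\label{R}
\D(\lambda)+\int\lambda\,\kappa=(2g-2)\int\lambda\,\mu\leq2R_v\,.
\end{equation}
For $v$ infinite we have moreover
\begin{equation}\label{area}
\int\rho\ll R_v\,.
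\end{equation}
To see this, consider a long flat cylinder of length $L$ and a point $x$ in its middle. By Laurent expansion the cylinder has $\theta$-mass $O(1)$, hence $\mu$-mass $\leq\frac12$. So the flux of $G(x,\cdot)$ is $\geq\frac14$ all along one half of it, and $L\ll\lambda(x)$. If $x'$ is at an end, $\lambda(x)\leq\lambda(x')+O(1+\sqrt{L\D'})$, where $\D'$ is the energy of $\lambda$ on the cylinder. Hence $L\ll\lambda(x')+\D'$. Next to each end, inside the collar, lies a $\kappa$-mass $\gg1$. Summing over the cylinders and using \eqref{R} gives \eqref{area}.

The next lemma says that $\nu$ lives where $G$ is comparable to $\lambda$.

\begin{lem}\label{hardy}
For $\eps$ small and $g\geq\eps^{-2}$, we have $\displaystyle\int_{G(x,y)<\eps\lambda(y)}\lambda(y)\,\nu\ll\eps R_v+\eps^{-2}N_v$, with an absolute constant.
\end{lem}
\pr The pairs with $U(x)+U(y)>\eps^2\lambda(y)$ contribute at most $4\eps^{-2}N_v$; we discard them. Fix $y$ with $\lambda=\lambda(y)>0$ and $U(y)\leq\eps^2\lambda$. If $v$ is finite we work on the skeleton, we may assume that $y$ is inside an edge, and we put $B=\{y\}$. Otherwise $B$ is the unit ball about $y$. Let $u>0$ be the solution of
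\[dd^cu=u\,k-\delta_y\,,\qquad\text{where }k=(\eps\lambda)^{-1}\mu_{|C\smallsetminus B}\,.\]
The measure $uk$ has mass $1$, and $u(x)=G(x,y)+\int u\mu-\int G(x,\cdot)\,uk$.

If $v$ is finite put $b=u(y)=\max u$. If $v$ is infinite let $b$ be the minimum of $u$ on the ball of radius $\frac12$. Then $b\gg1$, since $u$ dominates the Green function of $B$. By \eqref{grad}, $u=b+\ell+O(1)$ on the smaller ball, so $u\ll b$ outside it. In both cases we find
\[|u(x)-G(x,y)|\leq\eps\lambda+O(\eps b)\qquad\text{when }U(x)\leq\eps^2\lambda\,.\]
Letting $x$ tend to $y$ gives $\lambda\ll b$. So the points $x$ that we must consider satisfy $u(x)\ll\eps b$.

Let $\chi(x)$ be $\partial_yG(x,y)$, resp.\ $\bar\partial_yG(x,y)$ in a unit frame. It is harmonic away from $y$. For $r<b$ let $D(r)$ be its energy on $\{u<r\}$, and put $D_0=\int|\chi|^2k$. The function $u_r=\min(u,r)$ satisfies $-dd^cu_r=m_r-uk_{|\{u<r\}}$, with $m_r\geq0$ carried by $\{u=r\}$. Integrate by parts $(r-u_r)\,dd^c|\chi|^2$, and the inequality $|\nabla\chi|^2\geq\nabla u_r\cdot\nabla(|\chi|^2/u_r)$. We get
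\[2\int_0^rD\leq\int|\chi|^2m_r\leq r\,(D(r)+D_0)\,.\]
So $r^{-2}\int_0^r(D-D_0)$ is nondecreasing, and $D(r)\leq4(r/r')D(r')+2D_0$ for $2r\leq r'<b$. The energy of $\chi$ on our set is therefore $\ll\eps D(b/2)+D_0$.

Let $\theta(y)$ be the density of $\theta$ with respect to $dy$, resp.\ $\rho$. If $v$ is finite, $D(b/2)\leq\theta(y)$. If $v$ is infinite, $\int|\partial\chi|^2\ll\theta(y)$. The integral of $|\partial\chi|^2-|\bar\partial\chi|^2$ over $\{u<r\}$ is the signed area enclosed by $\chi(\{u=r\})$. By the isoperimetric and Cauchy--Schwarz inequalities it is $O(D'(r))$, the flux of $u$ being at most $1$. So $D\ll\theta(y)+D'$. Also $D(r)\ll1$, by Green's formula on the circle of radius $\frac12$ and \eqref{grad}. Hence $D(b/2)\ll\theta(y)+\exp(-cb)\ll\theta(y)+1/\lambda$, with $c>0$ absolute.

Now multiply by $\lambda(y)$ and integrate over $y$. The term $\eps D(b/2)$ gives $O(\eps R_v)$, by \eqref{area}. The term $D_0$ gives $\eps^{-1}$ times the $\mu$-mean of the energy of $G(x,\cdot)$ (outside the unit ball if $v$ is infinite), which is $O(R_v/\eps g)$.\qed

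\subsection{The height is small}
This is the step where the gonality enters.

\begin{lem}\label{neck}
$N\ll(w+R)\Bigl(\dfrac1g+\dfrac{\log2\gamma}{\gamma}\Bigr)$.
\end{lem}
\pr At each place put
\[f(x,y)=\int\max\bigl(-G(z,x),-G(z,y)\bigr)\,\mu(z)=\frac12\int|G(z,x)-G(z,y)|\,\mu(z)\,.\]
By the first expression $L=\xi_x+\xi_y+f$ is semipositive. Since $f\geq0$ and $(\xi_x+\xi_y)^3=0$, we have $L^3\geq2\SI f\,\mu_x\mu_y\geq N/g$. By the arithmetic Hilbert--Samuel and Minkowski theorems \cite{Z2}, some multiple $n(\xi_x+\xi_y)$ has a nonzero section $s$ with
\[\log\|s\|_v\leq n(f+c_v)\,,\qquad\textstyle\sum c_v\leq-N/7g\,.\]
Its order of vanishing $j$ along $\Delta$ is at most $n/\gamma$. Its leading term is a nonzero section $s'$ of $2n\xi+j\omega$ on $C$, and $\log\|s'(x)\|$ is the value at $y=x$ of the function $y\mapsto\log\|s(x,y)\|+jG(x,y)$, whose $dd^c$ is $\geq-n\mu$.

At a finite place, the maximum principle on the residue disc of $x$ gives $\log\|s'\|\leq nc_v+j\lambda$, because $f(x,\bar x)=0$. At an infinite place we use the ball of radius $1/\gamma$, on which $f\ll1/\gamma$ by \eqref{grad}; this adds an error $j\log\gamma+O(n/\gamma)$. Since $\theta$ is nef,
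\[0\leq\theta\cdot(2n\xi+j\omega)+\SI\log\|s'\|\,\theta\leq n\Bigl(\frac wg-\frac N7+\frac{2w+R+O(g\log2\gamma)}\gamma\Bigr)\,.\]
We conclude with $g\leq R$.\qed

\begin{lem}\label{small}
For any sequence of curves over $\bar\Q$ with torsion Ceresa class and gonality tending to infinity, we have $g\leq R\ll w\ll R$, $N=o(w)$ and $h=o(w)$. Moreover $\SI\min(G,\lambda(x))\,\nu\gg w$.
\end{lem}
\pr We have $\SI\lambda\,\nu=2R$. So Lemma \ref{hardy}, with a small fixed $\eps$, and \eqref{U} give
\[\SI G\,\nu\geq\SI\min(G,\lambda(x))\,\nu\geq\eps R-O(N)\,.\]
The left-hand side is at most $5w$, by \eqref{zh} and $h\geq0$. Thus $R\ll w+N$, and Lemmas \ref{gon} and \ref{neck} give $R\ll w$ and $N=o(w)$. By Lemma \ref{cas} and \eqref{U}, $h\leq12N+6w/g=o(w)$. Finally \eqref{zh} gives $w\ll\SI G\,\nu\leq2R+O(g)$.\qed

\subsection{Construction of an involution}
We return to our sequence of curves. Put $\beta=\theta+\omega+\lambda$ and $A=\beta_x+\beta_y$. The bundles $\omega+\lambda$ and $\beta$ are nef, being semipositive and at least as large as a nef bundle. We have $\deg\beta=3g-2$, and $w\leq\beta^2\ll w$ by \eqref{R}.

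\begin{lem}\label{sesh}
There is a bounded curve $Z$ with $(Z,\Delta)<0$.
\end{lem}
\pr Suppose not, and fix a small $a_0>0$. If an irreducible curve $Z$ has $(a_0A-t)\cdot Z\leq0$ on the generic fibre, then $a_0(3g-2)(d_1+d_2)\leq-\tr z\leq(2g\tr z^\dagger z)^{1/2}$. By \eqref{adj} such curves would form a bounded curve with $(Z,\Delta)<0$. So, by Nakai's criterion, $L=a\beta_x+b\beta_y-t$ is ample on the generic fibre for $a,b\geq a_0$, for almost all terms of the sequence. Put
\[\E(a,b)=\sup\,(P^3-L^3)\,,\]
where $P=L+u$ runs over the semipositive metrics on $L$, on any birational model of $C\times C$, such that $\SI u\,\beta_x\beta_y=0$. We will prove
\begin{equation}\label{chain}
w\ll\E(2,2)\leq\E(a_0,a_0)\leq h+O(a_0w)\,,
\end{equation}
with constants independent of $a_0$. This contradicts $h=o(w)$.

We use the following facts on the arithmetic volume. First, $\vol(P)\geq P^3$ for $P$ semipositive. Next, the volume of a big bundle is the supremum of $Q^3$ over the nef bundles $Q$ which it dominates on birational models \cite[Theorems 0.4.2 and 0.4.3]{Mo}. Finally, for nef $Q,Q'$ we have $\vol(Q-Q')\geq Q^3-3Q^2Q'$ \cite{Y} and $Q^3(Q'^3)^2\leq(QQ'^2)^3$ \cite{I}.

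For $a=b=a_0$ we have $PA^2=a_0A^3$, so these facts give $P^3\leq a_0^3A^3$. Since $L^3=a_0^3A^3-12a_0\theta\beta-h$, the last inequality of \eqref{chain} follows.

For the middle one, let $P$ be admissible for $(a,b)$, let $\delta>0$ with $a-\delta\geq a_0$, and let $c$ be a large constant. Then $P+c-\delta\beta_x$ dominates a nef metric on the same bundle, and has volume at least $(P+c)^3-3\delta(P+c)^2\beta_x$. Take a nef bundle $Q$ which nearly computes this volume, view it as a singular metric, and take the maximum with the nef metric. The terms in $c$ cancel, since $\beta_x^2=0$ on the generic fibre. We obtain a semipositive metric $P'\leq P-\delta\beta_x$ with
\[P'^3\geq P^3-3\delta P^2\beta_x-\delta^2\,.\]
Normalizing $P'$ adds a nonnegative constant, which increases $P'^3$. The measure $c_1(t)c_1(\beta_x)$ is zero, $t$ being flat on the fibres; so $uL\beta_x=0$. Also $u^2\beta_x\leq0$ by the local Hodge index theorem \cite{YZ}. Hence $P^2\beta_x\leq L^2\beta_x$, and $\E(a-\delta,b)\geq\E(a,b)-\delta^2(1+3L\beta_x^2)$. Subdividing, we see that $\E$ is nonincreasing in $a$, and likewise in $b$.

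For the first inequality take $L=2A-t$ and $F=\min(G,\lambda(x))$. The bundles $A-t$, $2A-\hat\Delta$ and $2A-\lambda(x)$ are semipositive; for the first two, use that $\theta_x+\theta_y-t$ is nef. So $2A-F$ is semipositive, being a maximum of two semipositive metrics, and so is $L-\eps F$ for $0<\eps\leq\frac12$. After normalization it gives
\[\E(2,2)\geq3\eps\Bigl(\SI F\nu-\frac{2g}{(3g-2)^2}\SI F\beta_x\beta_y\Bigr)+3\eps^2F^2L-\eps^3F^3\,.\]
We have $\int F\beta_x\beta_y\leq\int G\beta_x\beta_y=\D(\lambda)$, so the bracket is $\gg w$ by Lemma \ref{small}. It remains to see that $F^2L$ and $F^3$ are $O(w)$.

Write $F=\hat\Delta-\Delta_+$, where $\Delta_+$ is the diagonal with Green function $G-F$, and expand. The terms without $\Delta_+$ are combinations of $h$, $\theta\xi$, $\theta\beta$ and $\xi\beta$ with bounded coefficients. To the other terms apply \eqref{ind} with $\hat D=\Delta_+$. The restrictions to $\Delta$ are products of $\theta$, $\omega$ and $\omega+\lambda$, hence $O(w)$. On the open set where $G>F$ we have $\Delta_+=\hat\Delta-\lambda(x)$. So at a finite place the integral vanishes, since $G=F$ on the square of the skeleton. At an infinite place it is $\ll\int\ell\,\beta_x\beta_y\ll g$.\qed

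\begin{lem}\label{inv}
The curve $Z$ is the graph of an involution $\iota$, and $C/\iota$ has genus $o(g)$.
\end{lem}
\pr Replace $Z$ by its normalization, with projections $p_1,p_2$ to $C$. Put $\tau=\tr z/2g$ and $\alpha_i=\tau/d_i$; these numbers have nonzero limits. On $Z\times C$ put
\[m_i=(p_i\times1)^*t\,,\quad G_i=(p_i\times1)^*G\,,\quad M_1=m_2-\alpha_1m_1\,,\quad M_2=m_1-\alpha_2m_2\,.\]
The restriction of $M_i$ to the graph of $p_i$ is $L_i=t_{|Z}+2\alpha_ip_i^*\theta$, of degree $0$. Applying \eqref{ind} to this graph gives
\begin{equation}\label{graph}
-L_i^2+\SI G_i\,\nu_{M_i}=-(m_i+p_i^*\xi+\xi_y)\,M_i^2\,.
\end{equation}
By the projection formula, each triple product of $m_1,m_2$ is of the form $t^2t_a$ with $\|a\|$ bounded. It is $o(w)$ by Lemmas \ref{cas} and \ref{small}. The Deligne pairings $-\lr{M_i,M_i}$ along the two factors are nef, and dominated by bounded multiples of $\theta$ and of $p_1^*\theta+p_2^*\theta$. As $\xi\leq\theta/g$, the right-hand side of \eqref{graph} is at most $o(w+I)$, where $I=p_1^*\theta\cdot p_2^*\theta$.

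The marginals of $\nu_{M_i}$ are dominated in the same way. The bundle $p_1^*\theta/d_1-p_2^*\theta/d_2$ has degree $0$ and square $\geq-2I$. So \eqref{U} and \eqref{hit} show that the negative part of $G_i$ contributes $O(N+\sqrt{NI/g})$ to \eqref{graph}. Therefore the nonnegative numbers $-L_i^2$ and $\SI\max(G_i,0)\,\nu_{M_i}$ are $o(w+I)$. Since
\[8\alpha_1\alpha_2I-O(w)=-(L_1-L_2)^2\leq-2L_1^2-2L_2^2\,,\]
we get $I\ll w$, and these numbers are $o(w)$.

Fix a small $\eps$, and let $S_i$ be the set where $G_i\geq\eps\lambda(y)$. By (ii), $\|M\|_S^2=\sum\int_S\lambda(y)\,\nu_M$ defines a seminorm for every $S$. By Lemma \ref{hardy} and what precedes, the four numbers
\[\|m_1\|^2_{S_1^c}\,,\qquad\|m_2\|^2_{S_2^c}\,,\qquad\|m_2-\alpha_1m_1\|^2_{S_1}\,,\qquad\|m_1-\alpha_2m_2\|^2_{S_2}\]
are $O(\eps w)$. If $\lim\alpha_1\alpha_2\neq1$, it follows that $\|m_1\|^2\ll\eps w$ on each of $S_1^c$, $S_1\smallsetminus S_2$ and $S_1\cap S_2$. This is impossible for $\eps$ small, because the sum of the three is $2d_1R\gg w$.

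Thus $d_1d_2=(Z,\Delta)^2\leq(Z,Z)\leq\min(d_1,d_2)$. So $Z$ is the graph of an automorphism, with $2g+o(g)$ fixed points. The Hurwitz formula gives the result.\qed

\subsection{Proof of the Theorem}
Let $\pi:C\to C'=C/\iota$ be the quotient map; we denote with a prime the objects attached to $C'$. The Ceresa class of $C'$ is torsion and its gonality tends to infinity, so Lemma \ref{small} applies to $C'$. We have $g'\to\infty$ and $\eta:=g'/g\to0$. The bundle $\zeta=\xi-\frac12\pi^*\xi'$ has degree $0$. Put
\[s=-\zeta^2=\xi\cdot\pi^*\xi'\geq0\,,\qquad S=gg's+\eta w+w'/\eta\,.\]
By Lemma \ref{cas} and \eqref{zh},
\begin{equation}\label{end}
4\theta_p\theta_e\leq3\SI G\,\nu_{p,e}-\SI G\,\sigma_{p,p}+4\xi\theta_p\,.
\end{equation}
We show that the left-hand side is $\gg S$, and that each term on the right is at most $o(S)$. For the last term this is clear, as $\xi\theta_p\leq w/g$.

\smallskip
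\emph{The left-hand side.} Let $\alpha\in J'$ be the class of $\pi_*\zeta$; then $\lr{\alpha,\alpha}\leq2s$. We have $\theta_e=\frac12\pi^*(\theta'-\lr{\cdot,\alpha}+\frac12\lr{\alpha,\alpha})$, and $\theta\cdot\pi^*\theta'=gg's+\eta w+w'/2\eta$. Hence
\[\theta\theta_e=\tfrac12\theta\cdot\pi^*\theta'-\tfrac g4\lr{\alpha,\alpha}\gg S\,,\qquad\theta_e^2=\tfrac12\bigl(w'+(g'-1)\lr{\alpha,\alpha}\bigr)=o(S)\,,\]
and $\theta_p\theta_e=\theta\theta_e-\theta_e^2\gg S$.

\smallskip
\emph{The term with $\sigma_{p,p}$.} Comparing Laplacians, we have at each place
\begin{equation}\label{GG}
G(x,y)+G(x,\iota y)=G'(\pi x,\pi y)-q(x)-q(y)\,,
\end{equation}
with $dd^cq=\pi^*\mu'-2\mu$ and $\int q\,(2\mu+\pi^*\mu')=0$. By \eqref{hit}, $\sum\D(q)\leq4s$, so $\SI q\,\mu$ and $\SI q\,\pi^*\mu'$ are $O(s)$. The curvature of $\theta_e$ is $\frac{g'}2\pi^*\mu'$. From \eqref{hit} and \eqref{U} we get
\begin{equation}\label{UU}
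\SI(U'\circ\pi)\,\theta\ll N'/\eta+gs=o(S)\,,\qquad\SI U\,\theta_e\ll\eta N+g's=o(S)\,.
\end{equation}
Now Lemma \ref{cas} $a)$, \eqref{GG} and \eqref{U} give $-\SI G\,\sigma_{p,p}\leq2\SI(U'\circ\pi+q)\,\theta_p\leq o(S)$.

\smallskip
\emph{The term with $\nu_{p,e}$.} By (iii) and Kadison's inequality $T_f^2\leq T_{f^2}$, we have
\[\int f(x)f(y)\,\nu_{p,e}=\tr(eT_fpT_f)\leq\tr(eT_{f^2})=2\int f^2\theta_e\,.\]
Hence $\int k\,\nu_{p,e}\leq2\int k(x,x)\,\theta_e$ for every continuous kernel $k$ of positive type. At a finite place take $k=G$. At an infinite place let $k$ be $G$ averaged in each variable against the harmonic measure of the ball of radius $\frac14$. Then $k(x,x)\ll\lambda(x)$. Up to functions of one variable, which have integral $0$ against $\nu_{p,e}$, the difference $G-k$ is $O(1+\ell)$ and vanishes for $\dist\geq1$. We have $|\nu_{p,e}|^2\leq\nu_{p,p}\,\nu_{e,e}$, where $\nu_{p,p}\leq2\theta_x\theta_y$ and $\nu_{e,e}$ has mass $2g'$. So the Cauchy--Schwarz inequality gives
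\[\SI G\,\nu_{p,e}\ll\SI\lambda\,\theta_e+\sqrt{gg'}\,.\]
The last term is $g'/\sqrt\eta\ll\sqrt\eta\,S$. Letting $y$ tend to $x$ in \eqref{GG} and using \eqref{U}, we find on the support of $\theta_e$
\[\lambda\leq\lambda'\circ\pi-2q+2U+\tfrac12\log(\rho/\pi^*\rho')\,,\]
where the logarithm occurs only at the infinite places. The first three terms contribute $R'+O(g's)+o(S)=o(S)$, by \eqref{UU}. For the fourth we use $\theta_e\ll\pi^*\rho'$, Jensen's inequality and \eqref{area}. Its contribution is at most
\[g'\log O(R/g')\ll g'^{\,3/4}R^{1/4}\ll w'^{\,3/4}w^{1/4}\leq\sqrt\eta\,S\,.\]
Thus \eqref{end} fails, and the Theorem is proved.\qed

\medskip
\section{Complements}

Since the curves of gonality $\leq\gamma_0$ form a closed subvariety of $\mathcal M_g$, the Theorem replaces ``very general'' in Ceresa's theorem by an open condition when $g$ is large.

\begin{cor}
The Zariski closure in $\mathcal M_g$ of the locus where $\mathfrak z(C)$ is torsion has dimension at most $2g+2\gamma_0-5$. This locus contains no smooth plane curve of degree $>\gamma_0+1$, and no congruence modular curve of large genus.
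\end{cor}
\pr The first number bounds the dimension of the $\gamma_0$-gonal locus. A smooth plane curve of degree $d$ has gonality $d-1$, and the gonality of modular curves grows linearly with the genus \cite{A}.\qed

\begin{cor}
If $C$ has gonality $>\gamma_0$, the Poincar\'e formula $[C]=[\Theta]^{g-1}/(g-1)!$ fails in $A_1(J)\otimes\Q$, and the modified diagonal cycle is nonzero in $A_1(C^3)\otimes\Q$.
\end{cor}
\pr The class of a theta divisor $\Theta$ is invariant under $-1$, so the formula would imply $\mathfrak z(C)=0$. The second assertion follows from \cite[Theorem 1.5.5]{Z3}.\qed

\medskip
We have not computed $\gamma_0$; the example of \cite{BS} shows that $\gamma_0\geq3$. One may expect that a curve of large genus with torsion Ceresa class is in fact hyperelliptic. We do not prove this. When the gonality is bounded, Lemma \ref{neck} no longer makes $N$ negligible, and the last step requires $g'\to\infty$.

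\bigskip
\end{document}
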